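\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\ord}[1]{\mathrm{ord}_{#1}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title[Quadratic preperiodic points via Fermat equations]{Uniform boundedness of quadratic preperiodic points via generalized Fermat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 37P35, Secondary 11D41, 11G05}

\begin{abstract}
Let $K$ be a number field and let $d\ge6$. We prove unconditionally that the number of preperiodic points of $z^d+c$ in the union of all quadratic extensions of $K$ is bounded independently of $c\in K$. In fact, only finitely many $c\in K$ admit a periodic point of degree two over $K$, whatever the period; this fails for $2\le d\le5$. When $K=\Q$ and $d\ge8$ is a power of two, we use Frey-Hellegouarch curves to list all preperiodic points of degree at most two, for every rational $c$. There are never more than nine.
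\end{abstract}

\maketitle

\section{Introduction}

If $f$ is a polynomial of degree $d\ge2$ over a number field $K$, an algebraic number is called {\it periodic} if it is fixed by some iterate of $f$, and {\it preperiodic} if its forward orbit is finite. By a theorem of Northcott \cite{Nor}, only finitely many preperiodic points of $f$ have degree at most $D$ over $K$. Morton and Silverman \cite{MS94} conjectured that the number of those lying in $K$ is bounded in terms of $d$ and $[K:\Q]$ alone. Their conjecture asks for two kinds of uniformity, one in the map and one in the field. For torsion points on elliptic curves, the first was obtained over $\Q$ by Mazur \cite{Maz}, and the second was obtained for quadratic fields by Kamienny \cite{Kam}.

The standard test case is the family
\begin{equation}\label{uni}
f(z)=z^d+c .
\end{equation}
Looper \cite{Loo} derived uniformity in $c$ from the $abc$ conjecture when $d\ge5$. Over $\Q$, precise conjectures were made by Hutz \cite{Hut}, and were related to Fermat-Catalan equations by Panraksa \cite{Pan}. Doyle and Poonen \cite{DP} showed that it is enough to bound periodic points. For a fixed field, the problem has recently been solved in nearly all degrees by Zhang \cite{Zha}.

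\begin{theorem}[Zhang]\label{thm:Zhang}
Let $K$ be a number field. Suppose that $d\ge4$, or that $d=3$ and $\sqrt{-3}\notin K$. Then the number of preperiodic points of $z^d+c$ in $K$ is bounded independently of $c\in K$.
\end{theorem}

The first question involving infinitely many fields is whether a bound persists when $c$ ranges over $K$ and the points range over all quadratic extensions of $K$. New cycles can certainly appear in this way. For example, $z^2-71/48$ has a cycle of length six in $\Q(\sqrt{33})$; see \cite{FPS}, and \cite{DFK} for a detailed study of quadratic points when $d=2$. For elliptic curves over $\Q$, the corresponding question reduces to Mazur's theorem by quadratic twisting. That reduction uses the group law, and does not carry over to (\ref{uni}).

In this paper we answer the question for every $d\ge6$.

\begin{theorem}\label{thm:main}
Let $K$ be a number field and let $d\ge6$. For all but finitely many $c\in K$, the polynomial $z^d+c$ has at most one fixed point $\alpha\in K$, and its preperiodic points of degree at most two over $K$ are precisely the numbers
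$$
\zeta\alpha,\quad\text{with }\ \zeta^d=1\ \text{ and }\ [K(\zeta):K]\le2
$$
(there being none if $\alpha$ does not exist). Consequently, the total number of preperiodic points of $z^d+c$ of degree at most two over $K$ is bounded, for $c\in K$, by a constant depending only on $K$ and $d$.
\end{theorem}

The first assertion is false for each $d\le5$, already over $\Q$. For periodic points, our argument also applies to families with arbitrarily many parameters.

\begin{theorem}\label{thm:general}
Let $K$ be a number field, let $e\ge6$, and let $f(z)=h(z^e)+c$, where $h\in\mathcal{O}_K[z]$ is monic and nonconstant, and $c\in K$. The number of periodic points of $f$ of degree at most two over $K$ is bounded by a constant depending only on $K$ and $\deg f$.
\end{theorem}

To prove these results, we compare a quadratic periodic point $x$ with its conjugate $y$, which is again periodic. The number $s=x/y+y/x$ lies in $K$, whichever quadratic field contains $x$. Local considerations show that $s$ gives a point on one of finitely many twisted Fermat curves of degree $d-1$. These curves depend neither on $f$, nor on the period, nor on the field $K(x)$, and so Faltings' theorem \cite{Fal} applies to all cases at once. The descent is in the style of Darmon and Granville \cite{DG}.

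Faltings' theorem does not identify the exceptional values of $c$. When $K=\Q$ and $d\ge8$ is a power of two, we replace it with Frey-Hellegouarch curves and find all of them (Theorem \ref{thm:explicit}). They are $0$ and $\pm1$, together with $71/16$ and $87/16$ when $d=8$.

We stress that $c$ always lies in the base field $K$. We do not treat parameters varying through infinitely many fields, nor points of degree three or more, as the full conjecture of Morton and Silverman would require.

The paper is arranged as follows. After fixing notation in Section \ref{s:notation}, we prove Theorems \ref{thm:main} and \ref{thm:general} in Section \ref{s:finiteness}. Section \ref{s:frey} collects what we need about equations of signature $(n,n,2)$. In Section \ref{s:small} we show that the finiteness in Theorem \ref{thm:main} fails for $d\le5$. The explicit classification occupies Section \ref{s:explicit}.

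\section{Notation}\label{s:notation}

By a {\it valuation} we mean a nontrivial additive non-archimedean valuation $v$ on an algebraic closure $\overline{K}$ of $K$. We write $\mu_e$ for the group of $e$th roots of unity, $\omega$ for a primitive cube root of unity, and $\ord{p}$ for the usual $p$-adic valuation on $\Q$. The point at infinity is never counted as a preperiodic point.

All of our polynomials have the shape
\begin{equation}\label{shape}
f(z)=h(z^e)+c,
\end{equation}
where $e\ge2$, $h\in\mathcal{O}_K[z]$ is monic and nonconstant, and $c\in K$. Changing $c$ if necessary, we assume that $h(0)=0$. The family (\ref{uni}) is the case $h(z)=z$, $e=d$. We put
$$
d=\deg f,\qquad n=d-1\qquad\text{and}\qquad \Phi(X,Y)=\frac{f(X)-f(Y)}{X-Y}.
$$

A {\it rational pair} for $f$ is a set $\{x,y\}$ of two distinct periodic points which is stable under $\mathrm{Gal}(\overline{K}/K)$. Thus $x$ and $y$ either both lie in $K$, or are conjugate and quadratic over $K$. We write $x_j$ and $y_j$ for the images of $x$ and $y$ under the $j$th iterate of $f$. Since $f$ is injective on its periodic points, each $\{x_j,y_j\}$ is again a rational pair. Since $f(\zeta y)=f(y)$ for $\zeta\in\mu_e$, it also follows that $x\ne\zeta y$ for every such $\zeta$.

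\section{Finiteness results via descent and Fermat curves}\label{s:finiteness}

In this section, $f$ is as in (\ref{shape}). We begin with the local behaviour of two periodic points. The first part of the following lemma is the familiar construction of dynamical units (see \cite{Nar} and \cite{MS95}). The second rests on the standard description of the filled Julia set at a place of bad reduction (compare \cite{Ben} and \cite{Loo}).

\begin{lemma}\label{lem:local}
Let $x$ and $y$ be distinct periodic points of $f$, and let $v$ be a valuation.
\begin{enumerate}
\item If $v(c)\ge0$, then $v(x),v(y)\ge0$, $v(\Phi(x,y))=0$, and $v(x-\zeta y)=0$ for all $\zeta\in\mu_e\setminus\{1\}$.
\item If $v(c)<0$ and $\varepsilon=-v(c)/d$, then $v(x)=v(y)=-\varepsilon$. If moreover $v(d)=0$, then
$$
v(x/y-\zeta)\in n\varepsilon\Z\quad\text{for all }\zeta\in\mu_e .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
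Suppose that $v(c)\ge0$. If $v(z)<0$, then $v(f(z))=d\,v(z)<v(z)$, so periodic points are $v$-integral. If $m$ is a common period of $x$ and $y$, we have
$$
\prod_{j=0}^{m-1}\Phi(x_j,y_j)=\prod_{j=0}^{m-1}\frac{x_{j+1}-y_{j+1}}{x_j-y_j}=1 .
$$
Each factor is $v$-integral, and hence is a unit. Now $\Phi(X,Y)$ is the product of the forms $X-\zeta Y$, for $\zeta\in\mu_e\setminus\{1\}$, and a polynomial with coefficients in $\mathcal{O}_K$. This proves (1).

Suppose that $v(c)<0$. If $v(z)<-\varepsilon$, then $v(f(z))=d\,v(z)<v(z)$. If $v(z)>-\varepsilon$, then $v(f(z))=v(c)<-\varepsilon$. In neither case is $z$ periodic, so all periodic points have valuation $-\varepsilon$.

Assume in addition that $v(d)=0$. Let $z\ne z'$ have valuation $-\varepsilon$, with $v(z-z')>-\varepsilon$. Then $z/z'$ reduces to $1$, so the homogeneous part of degree $n$ of $\Phi(z,z')$ has valuation $v(d)-n\varepsilon=-n\varepsilon$. The other terms have larger valuation. Therefore
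\begin{equation}\label{drop}
v(f(z)-f(z'))=v(z-z')-n\varepsilon .
\end{equation}
The sequence $v(x_j-y_j)$ is bounded below by $-\varepsilon$, and by (\ref{drop}) it decreases by exactly $n\varepsilon$ at every step at which it exceeds $-\varepsilon$. It thus reaches $-\varepsilon$, and $v(x-y)\in-\varepsilon+n\varepsilon\Z$. The same holds for $v(x_1-y_1)$. Finally, for $\zeta\in\mu_e$, either $v(x-\zeta y)=-\varepsilon$, or (\ref{drop}) gives $v(x-\zeta y)=v(x_1-y_1)+n\varepsilon$. Dividing by $y$, we obtain (2).
\end{proof}

We next pass to a statement in which the field $K(x)$ no longer appears. Put
$$
K'=K(\mu_e)\qquad\text{and}\qquad\Theta=\{\zeta+\zeta^{-1}\;:\;\zeta\in\mu_e,\ \zeta\ne1\}.
$$
The set $\Theta$ has $\lfloor e/2\rfloor$ elements.

\begin{lemma}\label{lem:descent}
Let $\{x,y\}$ be a rational pair with $xy\ne0$, and put $s=x/y+y/x$. Then $s\in K$ and $s\notin\Theta$. If $v$ is a valuation with $v(K'^{\,\times})=\Z$ and $v(d)=0$, then the integers $v(s-\theta)$, for $\theta\in\Theta$, are all congruent modulo $n$.
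\end{lemma}

\begin{proof}
The number $s$ is Galois invariant. For $\theta=\zeta+\zeta^{-1}$, we have
\begin{equation}\label{factor}
xy\,(s-\theta)=(x-\zeta y)(x-\zeta^{-1}y)\ne0 .
\end{equation}
If $v(c)\ge0$, Lemma \ref{lem:local} gives $v(s-\theta)=-v(xy)$ for every $\theta\in\Theta$.

Suppose that $v(c)<0$, and put $t=x/y$. Then $t$ is a unit at $v$, and
$$
v(s-\theta)=v(t-\zeta)+v(t-\zeta^{-1}),
$$
where both terms lie in $n\varepsilon\Z$. We claim that the sum is divisible by $n$. This is clear if $\varepsilon\in\Z$. It is also clear if $\zeta=-1$, because the two terms are then equal and $2\varepsilon=-v(xy)\in\Z$.

There remains the case where $\varepsilon\notin\Z$ and $\zeta^2\ne1$. As $v(x)=-\varepsilon$, the extension $K'(x)/K'$ is quadratic and ramified at $v$. Its nontrivial automorphism exchanges $x$ and $y$, and acts trivially on the residue field. Hence $t^2$ reduces to $1$. But $\zeta^2$ does not reduce to $1$, because $v(e)=0$. Both terms therefore vanish.
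\end{proof}

\begin{proposition}\label{prop:ratios}
Let $e\ge6$. There is a finite set $T\subset\overline{K}\setminus\{0,1\}$, depending only on $K$, $d$ and $e$, such that $x/y\in T$ whenever $f$ is as in (\ref{shape}) and $\{x,y\}$ is a rational pair for $f$ with $xy\ne0$.
\end{proposition}

\begin{proof}
As $e\ge6$, we may fix three distinct elements $\theta_1,\theta_2,\theta_3$ of $\Theta$. Consider the elements of $K'^{\,\times}$ whose valuation is divisible by $n$ at every prime not dividing $d$. By the finiteness of the class group and the unit theorem, they fall into finitely many classes modulo $n$th powers. Let $R$ be a set of representatives. By Lemma \ref{lem:descent}, we can write
$$
\frac{s-\theta_1}{s-\theta_3}=\rho_1X^n\qquad\text{and}\qquad\frac{s-\theta_2}{s-\theta_3}=\rho_2Y^n,
$$
with $\rho_1,\rho_2\in R$ and $X,Y\in K'$. Eliminating $s$, we find that
$$
(\theta_2-\theta_3)\rho_1X^n+(\theta_3-\theta_1)\rho_2Y^n+(\theta_1-\theta_2)=0 .
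$$
This defines a smooth plane curve of degree $n\ge5$, which has finitely many $K'$-points by Faltings' theorem. There are finitely many such curves. Since $\rho_1X^n$ determines $s$, and $s$ determines $x/y$ up to inversion, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
As $e$ divides $d$, we may regard $e$ as fixed. We normalize $f$ so that $h(0)=0$.

Suppose first that $c\ne0$. If $y\in K$ is a nonzero periodic point, every other periodic point in $K$ belongs to $Ty\cup\{0\}$. There are thus at most $|T|+2$ periodic points in $K$. Next, let $x$ be a periodic point of degree two, with conjugate $y$. Then $f(x)$ also has degree two, since $x$ is one of its iterates. By Proposition \ref{prop:ratios}, we have $y=tx$ and $f(y)=t'f(x)$ for some $t,t'\in T$. Hence $x$ is a root of
$$
f(tz)-t'f(z).
$$
This polynomial has degree at most $d$ and constant term $(1-t')c\ne0$. There are therefore at most $d\,|T|^2$ possibilities for $x$.

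Now suppose that $c=0$. Choose a prime $p$ dividing $e$, a valuation $v$ with $v(p)>0$, and $\zeta\in\mu_e$ of order $p$. As $\zeta$ reduces to $1$, Lemma \ref{lem:local}(1) shows that distinct periodic points have distinct reductions. Those of degree at most two reduce into the quadratic extension of the residue field of $K$ at $v$, and so number at most $p^{2[K:\Q]}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f(z)=z^d+c$. If $0$ is periodic, then $c$ is a root of a monic polynomial over $\Z$. Moreover, all conjugates of $c$ have absolute value at most $2$, since otherwise the orbit of $0$ would be unbounded. We discard these finitely many $c\in K$, among them $c=0$.

Suppose that $f$ has a rational pair $\{x,y\}$. Then $t_j=x_j/y_j\in T$ for all $j$. From $x_{j+1}-y_{j+1}=x_j^d-y_j^d$, we see that
\begin{equation}\label{gamma}
\gamma_j:=\frac{y_{j+1}}{y_j^d}=\frac{t_j^d-1}{t_{j+1}-1}
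\end{equation}
belongs to a finite set independent of $c$. We have $c=(\gamma_j-1)y_j^d$, so $\gamma_j\ne1$. Taking $j=0$ gives $y_1=\gamma_0c/(\gamma_0-1)$, and then taking $j=1$ gives
$$
c^{\,d-1}=\frac{(\gamma_0-1)^d}{\gamma_0^d\,(\gamma_1-1)} .
$$
Thus only finitely many $c$ admit a rational pair, and we discard these as well.

For the remaining $c$, there is at most one periodic point of degree at most two. If there is none, there is no preperiodic point of degree at most two either. Otherwise it is a fixed point $\alpha\in K^\times$, with $c=\alpha-\alpha^d$, and its preimages are the numbers $\zeta\alpha$ with $\zeta\in\mu_d$. Suppose that there is a preperiodic point of degree at most two which is not of this form. Then its forward orbit contains a point $z$ with $f(z)=\zeta\alpha$ for some $\zeta\in\mu_d\setminus\{1\}$. Writing $\eta=z/\alpha$ and $w=1/\alpha$, we obtain
\begin{equation}\label{tail}
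\eta^d=1+(\zeta-1)w^n .
\end{equation}
Since $\eta^d\in K'$, the conjugates of $\eta$ over $K'$ lie in $\mu_d\,\eta$. There are at most two of them, so taking the norm shows that $\eta^2\in K'$. Hence $\eta^\delta\in K'$, where $\delta=\gcd(2,d)$, and $(w,\eta^\delta)$ is a $K'$-point on the curve
$$
Y^{d/\delta}=1+(\zeta-1)W^n .
$$
The exponents $d/\delta$ and $n$ are coprime, so this curve has genus $(d/\delta-1)(n-1)/2\ge4$. By Faltings' theorem, there are finitely many possibilities for $w$, and hence for $c$. This proves the first assertion. The second follows on applying Northcott's theorem to each exceptional value of $c$.
\end{proof}

\section{Background on equations of signature $(n,n,2)$}\label{s:frey}

Throughout this section, $n$ is a positive integer with $n\equiv7\pmod8$. We call a pair $(A,B)$ of coprime nonzero integers {\it admissible} if $A+B$ is a perfect square and $\ord{p}(AB)$ is divisible by $n$ for every odd prime $p$. The next result is well known for prime $n$, and the Frey-Hellegouarch curve in its proof is taken from Bennett and Skinner \cite{BS}. We give the details because we also need composite exponents such as $n=15$.

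\begin{proposition}\label{prop:frey}
There is no admissible pair $(A,B)$ with $64\mid B$.
\end{proposition}

\begin{proof}
Write $A+B=C^2$. As $C$ is odd, we may suppose that $C\equiv1\pmod4$. The elliptic curve
$$
E\;:\;Y^2+XY=X^3+\frac{C-1}{4}X^2+\frac{B}{64}X
$$
has invariants
$$
\Delta(E)=A\,(B/64)^2\qquad\text{and}\qquad c_4(E)=A+B/4 .
$$
These are coprime, so the model is minimal and $E$ is semistable. The point $(0,0)$ has order two.

Let $\ell$ be an odd prime. If $E[\ell]$ is reducible, then, by semistability, either $E$ or an $\ell$-isogenous curve has a rational point of order $\ell$ (see \cite[\S4.1]{Ser}). An $\ell$-isogeny preserves rational torsion of order prime to $\ell$. Now $n$ is neither a power of $3$ nor a power of $5$, so it is divisible by $15$ or by a prime $\ell\ge7$. If $E[\ell]$ were reducible for every prime $\ell\mid n$, some curve isogenous to $E$ would have a rational point of order $30$, or of order $2\ell\ge14$. This contradicts Mazur's theorem \cite{Maz}.

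We may thus choose a prime $\ell\mid n$ with $E[\ell]$ irreducible. The curve $E$ is modular (\cite{Wil}, \cite{TW}), and $\ell$ divides $\ord{p}(\Delta(E))$ for every odd prime $p$. By Ribet's theorem \cite{Rib}, $E[\ell]$ arises from a cuspidal newform of weight $2$ and level dividing $2$. There is no such form.
\end{proof}

We require two further results from the literature. The first is a special case of theorems of Ivorra \cite{Ivo} and Siksek \cite{Sik} on the equation $X^p+2^\beta Y^p=Z^2$. The second is part of \cite[Theorem 1.1]{BS}.

\begin{proposition}\label{prop:Ivorra}
If $n=7$, the only admissible pair $(A,B)$ with $8\mid B$ is $(1,8)$.
\end{proposition}

\begin{proposition}\label{prop:BS}
If $X^n+Y^n=2Z^2$ in pairwise coprime nonzero integers, then $X=Y=1$.
\end{proposition}

\section{The cases $d\le5$}\label{s:small}

The condition $e\ge6$ entered Proposition \ref{prop:ratios} through the need for three elements of $\Theta$. We now check that the finiteness in Theorem \ref{thm:main} really depends on it.

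\begin{proposition}
If $2\le d\le5$, there are infinitely many $c\in\Q$ for which $z^d+c$ has a fixed point of degree two.
\end{proposition}

\begin{proof}
Let $x$ and $y$ be the roots of $z^2-Pz+Q$, where $P,Q\in\Q$ and $P^2<4Q$. If $(x^d-y^d)/(x-y)=1$, then $c=x-x^d=y-y^d$ is rational and $x$ is fixed by $z^d+c$. Each $c$ has at most $d$ fixed points, so it suffices to find infinitely many such $(P,Q)$.

For $d=2$, take $P=1$ and $Q\ge1$. For $d=3$ and $d=4$, take $P\ge2$, with $Q=P^2-1$ and $Q=(P^3-1)/(2P)$ respectively. For $d=5$, the condition is $P^4-3P^2Q+Q^2=1$, and we may take $Q=(3P^2+W)/2$ whenever
$$
W^2=5P^4+4,\qquad W>0 .
$$
This quartic curve contains the six points $(0,\pm2)$ and $(\pm1,\pm3)$, and is birational over $\Q$ to $Y^2=X^3-80X$. The latter has at most four rational torsion points \cite[Proposition X.6.1]{Sil}, and hence has infinitely many rational points.
\end{proof}

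\section{The case $d=2^k$}\label{s:explicit}

In this final section we take $K=\Q$ and $f(z)=z^d+c$, where $d=2^k$ and $k\ge3$. Then $n\equiv7\pmod8$, so the results of Section \ref{s:frey} are available.

\begin{theorem}\label{thm:explicit}
Let $d\ge8$ be a power of two and let $c\in\Q$. The preperiodic points of $z^d+c$ of degree at most two over $\Q$ are given by the following table. In particular, there are at most nine of them.
$$
\renewcommand{\arraystretch}{1.2}
\begin{array}{|c|c|}\hline
c & \text{preperiodic points}\\ \hline
0 & 0,\ \pm1,\ \pm i,\ \pm\omega,\ \pm\omega^2\\ \hline
-1 & 0,\ \pm1,\ \pm i\\ \hline
1 & \pm\omega,\ \pm\omega^2\\ \hline
71/16\text{ or }87/16,\text{ with }d=8 & (\pm1\pm\sqrt{-5})/2\\ \hline
\alpha-\alpha^d,\text{ with }\alpha\in\Q\setminus\{0,1\} & \pm\alpha,\ \pm i\alpha\\ \hline
\text{all other values} & \text{none}\\ \hline
\end{array}
$$
\end{theorem}

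We first find the rational pairs, and then the strictly preperiodic points. Put $\beta=(1+\sqrt{-5})/2$ and $\beta'=1-\beta$. From $\beta^2=\beta-3/2$ we obtain $\beta^4=-2\beta+3/4$ and
\begin{equation}\label{beta}
\beta^8=\beta-87/16 .
\end{equation}

\subsection{Periodic points}

\begin{proposition}\label{prop:pairs}
Let $\{x,y\}$ be a rational pair for $f$. If $xy=0$, then $c\in\{0,-1\}$. Otherwise, one of the following holds:
\begin{enumerate}
\item $c=0$ and $\{x,y\}=\{\omega,\omega^2\}$;
\item $c=1$ and $\{x,y\}=\{-\omega,-\omega^2\}$;
\item $d=8$, $c=87/16$ and $\{x,y\}=\{\beta,\beta'\}$;
\item $d=8$, $c=71/16$ and $\{x,y\}=\{-\beta,-\beta'\}$.
\end{enumerate}
\end{proposition}

Conversely, each of these four pairs is permuted by the corresponding polynomial. If $0$ is periodic, then $c$ is an integer with $|c|\le2$, as in Section \ref{s:finiteness}. The orbit of $0$ is unbounded for $c\in\{1,\pm2\}$, which proves the first assertion.

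From now on, suppose that $xy\ne0$. Put $t=x/y$, write $s=t+t^{-1}=b/r$ with $b$ and $r$ coprime integers and $r>0$, and set
$$
a=b+2r\qquad\text{and}\qquad g=b^2-2r^2 .
$$
The set $\Theta$ contains $-2$, $0$ and $\pm\sqrt2$, so $abg\ne0$. No odd prime divides two of $a$, $b$ and $g$. An odd prime $p$ is unramified in $\Q(\mu_d)$, so Lemma \ref{lem:descent} applies to a valuation with $v(p)=1$. It shows that $v(a)$, $v(b)$ and $v(b\pm\sqrt2\,r)$ are congruent modulo $n$. One of the first two is zero, and therefore
\begin{equation}\label{powers}
\ord{p}(a)\equiv\ord{p}(b)\equiv\ord{p}(g)\equiv0\pmod n\quad\text{for all odd primes }p.
\end{equation}
Our ternary equations come from the identities
\begin{equation}\label{identities}
a^2+g=2(b+r)^2\qquad\text{and}\qquad b^2-g=2r^2 .
\end{equation}
For the rest of the proof, $v$ denotes a valuation with $v(2)=1$.

\subsubsection{The case $\ord{2}(c)\ge0$}
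By Lemma \ref{lem:local}(1) and (\ref{factor}), $v(b-\theta r)$ is independent of $\theta\in\Theta$. In particular, $\ord{2}(g)=2\,\ord{2}(b)$. If $b$ were even, $r$ would be odd and we would have $\ord{2}(g)=1$. Hence $b$ is odd, and so are $a$ and $g$. By (\ref{powers}), all three are $n$th powers.

If $b+r\ne0$, then Proposition \ref{prop:BS} and the first identity in (\ref{identities}) give $a^2=g=1$ and $b+r=\pm1$. Since $r=a-(b+r)$ is positive, we find that $r=2$ and $b=-3$, contrary to (\ref{powers}). Thus $b+r=0$. This means that $s=-1$ and that $t$ is a primitive cube root of unity. In particular, $x$ and $y$ are complex conjugate elements of $\Q(\omega)\setminus\Q$.

The same conclusion applies to every pair $\{x_j,y_j\}$. By (\ref{gamma}), we then have $|y_{j+1}|=|y_j|^d$, and periodicity forces $|y_j|=1$. Hence $y_j^{-2}=x_j/y_j$ is a primitive cube root of unity, and $y_j\in\{\pm\omega,\pm\omega^2\}$. Taking real parts in $c=y_{j+1}-y_j^d$, we obtain
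$$
c=\mathrm{Re}(y_{j+1})+1/2\quad\text{for all }j .
$$
This gives cases (1) and (2).

\subsubsection{The case $\ord{2}(c)<0$}
By Lemma \ref{lem:local}(2), all periodic points have valuation $-\varepsilon<0$. As $xy\in\Q$, we have $\varepsilon\ge1/2$. The pairs in (3) and (4) are stable under $f$, so we are free to replace $\{x,y\}$ by another pair in its orbit. We choose one for which $v(x-y)$ is minimal, so that
\begin{equation}\label{minimal}
v(\Phi(x,y))\ge0 .
\end{equation}
Now
$$
\Phi(x,y)=y^n(t+1)(t^2+1)(t^4+1)\cdots(t^{d/2}+1),
$$
and $t$ is a unit at $v$. In particular, $s$ is $2$-integral and $r$ is odd. Put $s_1=s$ and $s_{j+1}=s_j^2-2$. Then $2v(t+1)=v(s+2)$ and $v(t^{2^j}+1)=v(s_j)$ for $j\ge1$, so (\ref{minimal}) yields
$$
\tfrac12\,v(s+2)+v(s_1)+\dots+v(s_{k-1})\ge n\varepsilon\ge n/2 .
$$
If $b$ were odd, the left hand side would vanish. Hence $b$ is even, $\ord{2}(g)=1$, and $v(s_j)=1$ for $j\ge2$. We conclude that
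\begin{equation}\label{twoadic}
\ord{2}(a)+2\,\ord{2}(b)\ge2^k-2k+3 .
\end{equation}

Suppose that $\ord{2}(b)=1$. By (\ref{powers}) and (\ref{identities}), the pair $(g/2,\,a^2/2)$ is admissible. By (\ref{twoadic}), we have $\ord{2}(a)\ge3$ if $k=3$, and $\ord{2}(a)\ge9$ if $k\ge4$. This contradicts Proposition \ref{prop:Ivorra} in the first case and Proposition \ref{prop:frey} in the second.

Therefore $4\mid b$ and $\ord{2}(a)=1$. We now use the admissible pair $(-g/2,\,b^2/2)$. If $k\ge4$, then (\ref{twoadic}) gives $\ord{2}(b)\ge5$, contradicting Proposition \ref{prop:frey}. So $k=3$, and Proposition \ref{prop:Ivorra} gives $g=-2$ and $b=\pm4$, whence $r=3$. The choice $b=4$ leads to $a=10$, contrary to (\ref{powers}). Thus $s=-4/3$.

Put $P=x+y\in\Q$. Then $P^2/(xy)=s+2=2/3$, so after relabelling we have $x=P\beta$ and $y=P\beta'$. By (\ref{beta}),
$$
x_1-y_1=P^8\sqrt{-5}\qquad\text{and}\qquad\Phi(x,y)=P^7 .
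$$
We claim that $P=\pm1$. Let $p$ be an odd prime and let $v'$ be a valuation with $v'(p)=1$, so that $v'(\beta)\ge0$. If $v'(c)<0$, then Lemma \ref{lem:local}(2) gives
$$
v'(P)\le v'(x)<0\qquad\text{and}\qquad v'(x)\le v'(x_1-y_1)\le8v'(P)+\tfrac12 .
$$
These are incompatible, as $v'(P)$ is an integer. Hence $v'(c)\ge0$, and Lemma \ref{lem:local}(1) gives $v'(P)=0$. At $2$, we have $v(P)\ge0$ by (\ref{minimal}), while $v(P)-1/2=v(x)<0$. So $v(P)=0$, and the claim follows.

We now have $x_1-y_1=\sqrt{-5}$. The valuation $v(x_1-y_1)$ is thus also minimal, and the argument just given shows that $x_1+y_1=\pm1$. Hence $x_1=\beta$ or $x_1=\beta-1=-\beta'$. Since $c=x_1-\beta^8$, we arrive at case (3) or case (4). This completes the proof of Proposition \ref{prop:pairs}.

\subsection{Strictly preperiodic points}

Suppose first that $c\notin\{0,\pm1\}$, and that $c\notin\{71/16,87/16\}$ if $d=8$. Then $f$ has no rational pair. As in Section \ref{s:finiteness}, if $f$ has a preperiodic point of degree at most two, it has a unique rational fixed point $\alpha$, with $\alpha\ne0,1$. The preimages of $\alpha$ of degree at most two are $\pm\alpha$ and $\pm i\alpha$. To see that there are no further points, we must show that (\ref{tail}) has no solution with $w\in\Q^\times$, $[\Q(\eta):\Q]\le2$ and $\zeta\in\{-1,\pm i\}$.

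\subsubsection{The equation $\eta^d=1-2w^n$}
Here $\eta\ne0$. A conjugate of $\eta$ has the form $\xi\eta$, where $\xi\in\mu_d$ lies in $\Q(\eta)$, so that $\xi^4=1$. Hence $\eta^4\in\Q$. Since $8\mid d$, it follows that $1-2w^n$ is a rational square. Write $w=M/N$ with $M$ and $N$ coprime integers and $N>0$.

If $N$ is odd, then $N^n$ and $N^n-2M^n$ are both odd squares. Reducing modulo $8$ shows that $M$ is even, and the admissible pair $(N^n,-2M^n)$ contradicts Proposition \ref{prop:frey}. If $N$ is even, the numerator of $1-2w^n$ is $N^n/2-M^n$. The pair $(-M^n,N^n/2)$ is then admissible, and again contradicts Proposition \ref{prop:frey}, since $n-1\ge6$.

\subsubsection{The equation $\eta^d=1-w^n\pm iw^n$}
Here $\Q(\eta)=\Q(i)$. Write $\eta^{d/4}=\lambda(M+Ni)$, with $\lambda\in\Q$ and with $M$ and $N$ coprime integers. As $d/4$ is even, taking norms shows that $M^2+N^2$ is a square. In particular, $M$ and $N$ have opposite parity. We have $(M+Ni)^4=U+Vi$, where
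$$
U=M^4-6M^2N^2+N^4\qquad\text{and}\qquad V=4MN(M^2-N^2)
$$
are coprime. From $\lambda^4U=1-w^n$ and $\lambda^4V=\pm w^n$, we deduce that
$$
w^n=\frac{\pm V}{U\pm V}.
$$
This fraction is in lowest terms, so $V$ is a nonzero $n$th power. The integers $M$, $N$ and $M^2-N^2$ are pairwise coprime, and the last is odd. Hence $n\mid\ord{p}(MN)$ for all odd $p$, and $\ord{2}(MN)\ge n-2\ge5$. One of the admissible pairs $(M^2,N^2)$ and $(N^2,M^2)$ therefore contradicts Proposition \ref{prop:frey}.

\subsubsection{The exceptional values of $c$}
If $c=0$, the preperiodic points are $0$ and the roots of unity, which gives the first row of the table.

If $c=-1$, then $0$ and $-1$ form a cycle, and Proposition \ref{prop:pairs} shows that there is no other periodic point of degree at most two. The preimages of this cycle of degree at most two are $0$, $\pm1$ and $\pm i$. A preimage $z$ of $1$ or $\pm i$ satisfies $z^d=2$ or $z^d=1\pm i$, and its valuation at $2$ shows that it has degree greater than two.

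If $c=1$, there is no rational periodic point, since $f(z)>z$ for all real $z$. The periodic points of degree at most two are thus $-\omega$ and $-\omega^2$, and every preperiodic point of degree at most two lies in $\Q(\omega)$. The preimages of $-\omega$ and $-\omega^2$ in this field are $\pm\omega$ and $\pm\omega^2$. The points $\omega$ and $\omega^2$ have none, because $\omega-1$ has norm $3$.

Finally, let $d=8$ and $c\in\{71/16,87/16\}$. Every periodic point has valuation $-1/2$ at $2$, so none is rational. By Proposition \ref{prop:pairs}, every preperiodic point of degree at most two lies in $\Q(\sqrt{-5})$, where the preimages of the two periodic points are $\pm\beta$ and $\pm\beta'$. A further preperiodic point would make one of
$$
-\beta-\frac{87}{16}=-\frac{95+8\sqrt{-5}}{16}\qquad\text{and}\qquad\beta-\frac{71}{16}=\frac{-63+8\sqrt{-5}}{16}
$$
an eighth power in $\Q(\sqrt{-5})$. Their norms are $9345/256$ and $4289/256$, neither of which is a square. This completes the proof of Theorem \ref{thm:explicit}.

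\begin{thebibliography}{99}

\bibitem{Ben} R. L. Benedetto, \emph{Preperiodic points of polynomials over global fields}, J. Reine Angew. Math. \textbf{608} (2007), 123--153.

\bibitem{BS} M. A. Bennett and C. M. Skinner, \emph{Ternary Diophantine equations via Galois representations and modular forms}, Canad. J. Math. \textbf{56} (2004), 23--54.

\bibitem{DG} H. Darmon and A. Granville, \emph{On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$}, Bull. London Math. Soc. \textbf{27} (1995), 513--543.

\bibitem{DFK} J. R. Doyle, X. Faber and D. Krumm, \emph{Preperiodic points for quadratic polynomials over quadratic fields}, New York J. Math. \textbf{20} (2014), 507--605.

\bibitem{DP} J. R. Doyle and B. Poonen, \emph{Gonality of dynatomic curves and strong uniform boundedness of preperiodic points}, Compos. Math. \textbf{156} (2020), 733--743.

\bibitem{Fal} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983), 349--366.

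\bibitem{FPS} E. V. Flynn, B. Poonen and E. F. Schaefer, \emph{Cycles of quadratic polynomials and rational points on a genus-$2$ curve}, Duke Math. J. \textbf{90} (1997), 435--463.

\bibitem{Hut} B. Hutz, \emph{Determination of all rational preperiodic points for morphisms of PN}, Math. Comp. \textbf{84} (2015), 289--308.

\bibitem{Ivo} W. Ivorra, \emph{Sur les \'equations $x^p+2^\beta y^p=z^2$ et $x^p+2^\beta y^p=2z^2$}, Acta Arith. \textbf{108} (2003), 327--338.

\bibitem{Kam} S. Kamienny, \emph{Torsion points on elliptic curves and $q$-coefficients of modular forms}, Invent. Math. \textbf{109} (1992), 221--229.

\bibitem{Loo} N. R. Looper, \emph{Dynamical uniform boundedness and the $abc$-conjecture}, Invent. Math. \textbf{225} (2021), 1--44.

\bibitem{Maz} B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{47} (1977), 33--186.

\bibitem{MS94} P. Morton and J. H. Silverman, \emph{Rational periodic points of rational functions}, Internat. Math. Res. Notices (1994), no. 2, 97--110.

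\bibitem{MS95} P. Morton and J. H. Silverman, \emph{Periodic points, multiplicities, and dynamical units}, J. Reine Angew. Math. \textbf{461} (1995), 81--122.

\bibitem{Nar} W. Narkiewicz, \emph{Polynomial cycles in algebraic number fields}, Colloq. Math. \textbf{58} (1989), 151--155.

\bibitem{Nor} D. G. Northcott, \emph{Periodic points on an algebraic variety}, Ann. of Math. (2) \textbf{51} (1950), 167--177.

\bibitem{Pan} C. Panraksa, \emph{Rational periodic points of $x^d+c$ and Fermat-Catalan equations}, Int. J. Number Theory \textbf{18} (2022), 1111--1129.

\bibitem{Rib} K. A. Ribet, \emph{On modular representations of $\mathrm{Gal}(\overline{\Q}/\Q)$ arising from modular forms}, Invent. Math. \textbf{100} (1990), 431--476.

\bibitem{Ser} J.-P. Serre, \emph{Sur les repr\'esentations modulaires de degr\'e $2$ de $\mathrm{Gal}(\overline{\Q}/\Q)$}, Duke Math. J. \textbf{54} (1987), 179--230.

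\bibitem{Sik} S. Siksek, \emph{On the Diophantine equation $x^2=y^p+2^kz^p$}, J. Th\'eor. Nombres Bordeaux \textbf{15} (2003), 839--846.

\bibitem{Sil} J. H. Silverman, \emph{The arithmetic of elliptic curves}, second ed., Graduate Texts in Mathematics, vol. 106, Springer, 2009.

\bibitem{TW} R. Taylor and A. Wiles, \emph{Ring-theoretic properties of certain Hecke algebras}, Ann. of Math. (2) \textbf{141} (1995), 553--572.

\bibitem{Wil} A. Wiles, \emph{Modular elliptic curves and Fermat's last theorem}, Ann. of Math. (2) \textbf{141} (1995), 443--551.

\bibitem{Zha} R. Zhang, \emph{Dynamical uniform boundedness for unicritical polynomials}, preprint (2026), arXiv:2609.13431.

\end{thebibliography}

\end{document}
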